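\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Thue Equations with Few Additions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of solutions of a Thue equation $|F(x,y)|=1$ is bounded in terms of the number $\sigma$ of additions needed to write down $F$, when multiplications and real constants are free. The bound depends neither on the coefficients nor on the degree $d$. More generally, $0<|F(x,y)|\le h$ has at most $ch^{2/d}+C(\sigma)h^{1/d}$ solutions, with $c$ absolute. This carries the theorem of Mueller and Schmidt on Siegel's conjecture from sparse forms to arbitrary nested expressions. We also treat inhomogeneous equations, and we confirm Dill's prediction for the solutions of one of them.
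\end{abstract}

\subjclass[2020]{Primary 11D59; Secondary 11D45, 11J68, 03C64}
\keywords{Thue equations, Siegel's conjecture, additive complexity, Thue-Siegel method, counting solutions}

\maketitle

\section{Introduction}

Let $F$ be an irreducible binary form of degree $d\ge3$ with integer coefficients and let $h\ge1$. By Thue's theorem \cite{T09}, the inequality
\begin{equation}\label{eq:thue}
0<|F(x,y)|\le h
\end{equation}
has finitely many solutions in integers. For $h=1$ their number was bounded in terms of $d$ by Evertse \cite{E83}. Bombieri and Schmidt \cite{BS87} obtained $O(d)$, which is the right order in general.

Siegel \cite{S29} had suggested that the number of integral points on a curve of positive genus should be governed by the number of its coefficients. For \eqref{eq:thue}, with the necessary dependence on $h$, this was established by Mueller and Schmidt \cite{MS88}: if $F$ has $s+1$ non-zero coefficients, there are $O(s^2h^{2/d}(1+\log h^{1/d}))$ solutions. See \cite{AB21} and \cite{B22} for refinements, \cite{MS95} for a right-hand side that grows with $x$ and $y$, and \cite{ASS18} for forms that become binomials after a linear substitution.

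In \cite{D17}, Dill developed an explicit version of Bombieri's Thue-Siegel principle \cite{B82} and found that independence of the degree is not confined to sparse forms. He showed that
\begin{equation}\label{eq:dill}
(x-ay)(x^2+y^2)^{\frac{d-1}{2}}-y^d=x+y
\end{equation}
has at most $11$ solutions for odd $d\ge25$ and $|a|\ge2^{164d}$, although no coefficient on the left vanishes. His proof depends on the large parameter $a$, which gives an excellent rational approximation to the only real zero.

Much of \cite{D17} concerns the size of solutions. In fixed degree, that subject is overtaken by the effective form of Vojta's conjecture in the recent preprint \cite{O26}, from which Chudnovsky \cite{C26} has also drawn counting results for fixed degree and large discriminant. We make no use of \cite{O26}. Our concern is the dependence on the degree, and we obtain three results.

First, we identify a general reason for bounds like Dill's. The left-hand side of \eqref{eq:dill} is written with three additions. We prove that if $F$ can be written with $\sigma$ additions, then \eqref{eq:thue} has at most
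\[ c\,h^{2/d}+C(\sigma)\,h^{1/d}\]
solutions, where $c$ is absolute. No parameter has to be large, and irreducibility may be weakened to the non-vanishing of the discriminant. For example, one absolute constant bounds the number of solutions of all the equations
\[ \bigl((x^l+ay^l)^m+by^{lm}\bigr)^n+b'y^{lmn}=1\]
of degree at least $3$ and non-zero discriminant. That the number of additions bounds the number of real or $p$-adic zeroes in one variable is known from \cite{BC76}, \cite{R85} and \cite{R02}. We know of no earlier result of this kind for Thue equations.

Second, we allow a right-hand side that grows with $x$ and $y$. In particular, the number of solutions of \eqref{eq:dill} is absolutely bounded for all integers $a$ and all odd $d\ge13$.

Third, we show that for $d\geq25$ and large $|a|$ equation \eqref{eq:dill} has only the three or five solutions listed by Dill, a question he left open. This is a short argument, independent of the rest.

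The method of Mueller and Schmidt rests on two properties of a sparse form: its Newton polygon has few sides, and only few zeroes can be extremely close together. Both can fail after two additions. We replace the second by the fact that the discriminant is a non-zero integer. Together with the Thue-Siegel method, this leaves $O(\log\log d)$ exceptional solutions in each sector where $|F|$ is monotone on the unit circle. To remove the factor $\log\log d$ we prove an approximate version of the first property. It comes from the fact that $\log t$ cannot be approximated on long intervals with boundedly many additions.

This last step uses compactness, so we do not obtain a value for $C(\sigma)$. The bound with the factor $\log\log d$ is effective.

\section{Preliminaries}

The constants implied by $\ll$ are absolute and effective, except in Section \ref{sec:II}. We write $\|\cdot\|$ for the Euclidean norm of a vector, or of the coefficient vector of a linear form. The Mahler measure of a polynomial $g$ is $M(g)$. For algebraic $\alpha$, $M(\alpha)$ is that of its minimal polynomial over $\Z$.

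\begin{defn}
A monomial in $u_0,\dots,u_j$ is an expression $b\,u_0^{n_0}\cdots u_j^{n_j}$ with $b\in\R$ and $n_i\in\Z$. A function $f\in\R(t)$ has additive complexity at most $\sigma$ if there are non-zero $u_0=t,u_1,\dots,u_\sigma\in\R(t)$ such that each $u_j$ with $j\ge1$ is a sum of two monomials in $u_0,\dots,u_{j-1}$, and $f$ is a monomial in $u_0,\dots,u_\sigma$. The additive complexity of a binary form $F$ is that of $F(t,1)$.
\end{defn}

A real linear substitution in $F$ increases the complexity by at most $2$.

\begin{lem}\label{lem:zeroes}
Let $f\ne0$ have additive complexity at most $\sigma$. Then $tf'/f$ has additive complexity at most $\sigma^2+2\sigma$, and the number of distinct real zeroes and poles of $f$ is effectively bounded in terms of $\sigma$.
\end{lem}

\begin{proof}
Write $f^\dagger=tf'/f$. If $u_j=A+B$, then $u_j^\dagger=(AA^\dagger+BB^\dagger)/u_j$, where $A^\dagger$ and $B^\dagger$ are linear combinations of $1,u_1^\dagger,\dots,u_{j-1}^\dagger$. So $u_j^\dagger$ costs at most $2j-1$ further additions, and $f^\dagger$ costs $\sigma$ more.

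For the second claim, multiply each $u_j$ in turn by a monomial in its predecessors, so that no negative exponent occurs in its definition. The $u_j$ are then polynomials computed without division, and the theorem of Borodin and Cook \cite{BC76} bounds the number of their real zeroes. See \cite{R85} for the bound $2^{O(\sigma^2)}$.
\end{proof}

\begin{lem}\label{lem:mahler}
If $g$ is a polynomial of degree at most $d$ and $J\subset[0,1]$ is a closed interval of length $\ell>0$, then
\[2^{-d}\max_J|g|\le M(g)\le(4e/\ell)^d\max_J|g|.\]
\end{lem}

\begin{proof}
The first inequality follows by factoring $g$. For the second, Lagrange interpolation at $d+1$ equally spaced points of $J$ gives $|g|\le\frac{(4d/\ell)^d}{d!}\max_J|g|$ on the unit circle.
\end{proof}

We will use Bean's theorem \cite{Be94}: if $F$ is an integral form of degree $d\ge3$ with non-zero discriminant, the region $|F|\le h$ has area at most $16h^{2/d}$.

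The Thue-Siegel method enters only through the next lemma. Counts of this type are familiar from \cite{BS87} and \cite{MS88}.

\begin{lem}\label{lem:TS}
Let $d\ge3$ and $W\ge7$, and let $\alpha$ be real algebraic of degree $n\le d$ with $M(\alpha)\le e^{dW}$. Then the number of reduced fractions $p/q$, $q\geq1$, with
\[0<|\alpha-p/q|\le\max\{q,e^W\}^{-3d/4}\]
is $\ll1$.
\end{lem}

\begin{proof}
Order the fractions by their denominators and put $Q_i=\max\{q_i,e^W\}$. Then $(Q_iQ_{i+1})^{-1}\le2Q_i^{-3d/4}$. As $2\le Q_i^{1/10}$, this gives
\begin{equation}\label{eq:gapTS}
\log Q_{i+1}\ge\tfrac38d\log Q_i .
\end{equation}

Suppose that $d<60$. By the quantitative form of Roth's theorem (\cite{DR55}, \cite{BP88}), there is an effective absolute $c_1$ such that at most $c_1$ reduced fractions with $q\ge(2M(\alpha))^{c_1}$ satisfy $0<|\alpha-p/q|\le q^{-9/4}$. The others are counted by \eqref{eq:gapTS}.

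Now let $d\ge60$. By \eqref{eq:gapTS} we need only count the fractions with $\log q\ge60dW$. Liouville's inequality and $|\alpha|\le e^{dW}$ give $|\alpha-p/q|\ge e^{-dW}(e^{2dW}q)^{-n}$, so there are none if $n\le d/2$. Otherwise let $p_0/q_0$ be the first of them, and put
\[E=-\log|\alpha-p_0/q_0|,\qquad b=\tfrac{2n+1}{12}\log\bigl(8^nM(\alpha)^3q_0\bigr).\]
The Main Theorem of \cite{D17}, with $e=5$ and $\epsilon=\frac12$ in its notation, says the following. If $E/2>b$, then $|\alpha-p/q|\ge C^{-1}q^{-\kappa}$ for all $p$ and $q\ge1$, where
\[\kappa=5+\frac{5b}{E/2-b},\qquad
\log C=b+\frac\kappa5\log\bigl(2^{n+7}6^{n+1}M(\alpha)^{15}\bigr)+n(\kappa-5)E.\]
Here $b\le\frac d5(\log q_0+4dW)\le\frac d4\log q_0\le E/3$. Hence $\kappa\le15$ and $(\kappa-5)E\le30b$, so that $\log C\le(30d+1)b+48dW\le8d^2\log q_0$. Since $3d/4-15\ge d/2$, all our fractions satisfy $\log q\le16d\log q_0$. We conclude with \eqref{eq:gapTS}.
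\end{proof}

\section{Main Theorem}

Let $F=L_1\cdots L_d$ with complex linear forms $L_j$. We call $\delta\in(0,1]$ \emph{admissible} for $F$ if, for each real unit vector $u$, at most $d/2$ indices $j$ satisfy $|L_j(u)|<\delta\|L_j\|$. We write $\nu(F)$ for the number of critical points of $F^2$ on the unit circle, opposite points being identified.

\begin{main}
Let $F\in\Z[x,y]$ be a form of degree $d\ge3$ with non-zero discriminant and additive complexity at most $\sigma$, and let $h\ge1$.
\begin{enumerate}[label=(\alph*)]
\item The inequality $0<|F(x,y)|\le h$ has at most
\[c\,h^{2/d}+C(\sigma)\,h^{1/d}\]
solutions in integers.
\item If $0\le\gamma\le d/12$ and $\delta$ is admissible for $F$, then at most
\[C(\sigma)\,(h^2\delta^{-\gamma})^{\frac1{d-\gamma}}\]
primitive vectors $P\in\Z^2$ satisfy
\begin{equation}\label{eq:gen}
0<|F(P)|\le h\|P\|^\gamma .
\end{equation}
\item In both statements $C(\sigma)$ may be replaced by $c\,\nu(F)\log\log d$.
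\end{enumerate}
Here $c$ is an effective absolute constant and $C(\sigma)$ depends only on $\sigma$.
\end{main}

The proof takes four lemmata, of which the first two are about real functions only. The first would be false if real exponents were allowed, because $(t^\epsilon-1)/\epsilon$ tends to $\log t$. Its proof uses the valuation theory of van den Dries, Macintyre and Marker \cite{DMM94}, in the spirit of their non-definability results in \cite{DMM97}.

\begin{lem}\label{lem:nolog}
For each $\sigma$ there is $n>1$ such that no $g\in\R(t)$ of additive complexity at most $\sigma$ satisfies $|g(t)-\log t|\le1$ throughout $[1,n]$.
\end{lem}

\begin{proof}
Suppose that there is such a function $g_n$ for every $n\in\mathbb N$. Let $\cR_0$ be a non-principal ultrapower, indexed by $\mathbb N$, of the real field with restricted analytic functions and $\exp$. Let $\Z^*\subset\cR_0$ be the ultrapower of $\Z$. By compactness, some elementary extension $\cR$ of $\cR_0$ contains an element $t$ which exceeds every real number but is smaller than every positive infinite element of $\cR_0$. Here finite means bounded by a real number, and we write $y\asymp y'$ if $y/y'$ and $y'/y$ are finite.

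The constants and exponents in the expressions for the $g_n$ define elements of $\cR_0$ and $\Z^*$. Each exponent $N$ has a parity, so $y^N=\pm\exp(N\log|y|)$ is defined for $y\ne0$. By Lemma \ref{lem:zeroes}, the resulting expression $g$ has non-zero intermediate values outside a finite set, which lies in $\cR_0$. So it can be evaluated at $t$, and $|g(t)-\log t|\le1$ by transfer. Thus an element $\asymp\log t$ is obtained from $\cR_0$ and $t$ by finitely many field operations and powers $y^N$ with $y>0$ and $N\in\Z^*$. We show that this is impossible.

Call a field $K$ with $\R\subset K\subset\cR$ \emph{closed} if it is real closed and stable under the restricted analytic functions. It then contains $\exp y$ for finite $y\in K$, and $\log|y|$ for $y\in K$ with $y\asymp1$. Let $K\langle A\rangle$ be the smallest closed field containing $K$ and $A$. By \cite{DMM94}, Section 3, its value group for the natural valuation is the divisible hull of that of $K(A)$. In particular:
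\begin{itemize}
\item[$(*)$] If $K$ is closed and $A>0$ is not $\asymp$ any element of $K$, then every non-zero element of $K\langle A\rangle$ is $\asymp bA^q$ for some $b\in K$ and $q\in\Q$.
\end{itemize}

Let $\Lambda$ be the ring of all $N/q$ with $N\in\Z^*$ and $q$ an ordinary positive integer. Its finite elements are rational; this is where the integrality of the exponents is used. Call $y$ \emph{moderate} if $t^{-l}\le|y|\le t^l$ for some $l\in\mathbb N$. Call a closed field $K\supset\cR_0(t)$ \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item every moderate element of $K$ is $\asymp t^q$ for some $q\in\Q$;
\item $\log|y|\in K+\Lambda\log t$ for all $y\in K^\times$.
\end{enumerate}
By (i), a good field contains no element $\asymp\log t$. The field $\cR_0\langle t\rangle$ is good by $(*)$, because the moderate elements of $\cR_0$ are $\asymp1$ and $\cR_0$ is stable under $\log$. It remains to show that if $K$ is good, $0<y\in K$ and $N\in\Z^*$, then $A=y^N$ lies in a good extension of $K$. Note that $\log A\in K+\Lambda\log t$.

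Suppose first that $bA$ is moderate for some positive $b\in K$. Write $\log(bA)=b'+\lambda\log t$ with $b'\in K$ and $\lambda\in\Lambda$. Then $b'/\log t+\lambda$ is finite. If $\lambda$ were infinite, the element $b'/\lambda$ of $K$ would be $\asymp\log t$. So $\lambda$ is rational and $b'/\log t$ is finite. By (i), $b'$ itself is finite. Hence $A=b^{-1}t^\lambda\exp b'$ lies in $K$.

Otherwise, as $K$ is real closed, an element $bA^q$ with $b\in K$ and $q\in\Q$ can be moderate only if $q=0$. Now $(*)$ applies and shows that $K\langle A\rangle$ inherits (i) and (ii).
\end{proof}

\begin{lem}\label{lem:polygon}
For each $\sigma$ there is $C_1\geq1$ with the following property. Let $f\in\R[t]$ be non-zero, of degree at most $d$ and additive complexity at most $\sigma$, and put $T(s)=\log M(f(e^{-s}t))$. Then $\R$ is a union of at most $C_1$ intervals, on each of which $T$ differs from an affine function by at most $C_1d$.
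\end{lem}

\begin{proof}
The function $T/d$ has Lipschitz constant $1$. Put $\phi(s)=\frac1d\log|f(e^{-s})|$. Lemma \ref{lem:mahler} with $J=[e^{-1},1]$ gives $\phi(s)\le T(s)/d+1$ and $\max_{[s,s+1]}\phi\ge T(s)/d-3$. Therefore
\begin{equation}\label{eq:compare}
|\phi(s)-T(s)/d|\le4\quad\text{if $\phi$ is monotone on $[s-1,s+1]$}.
\end{equation}
We may assume that $\phi''$ is not identically zero, as otherwise $f$ has one term and $T$ is affine.

Let $n$ be given by Lemma \ref{lem:nolog} for the complexity $(\sigma+1)^2$. Put $L=\log n$ and fix $\epsilon\in(0,1)$ with $L(e^{\epsilon L}-1)\le1$. Cut $\R$ at the zeroes of $f(e^{-s})$, $\phi'$, $\phi''$ and $\phi'''\pm\epsilon\phi''$. These are non-zero rational functions of $e^{-s}$, and by Lemma \ref{lem:zeroes} the number of pieces is bounded in terms of $\sigma$. On each piece we have either $|\phi'''|<\epsilon|\phi''|$ throughout or $|\phi'''|>\epsilon|\phi''|$ throughout.

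A piece of the first kind has length at most $L$. Indeed, if it contained $[s_0-L,s_0]$, then
\[g(t)=\frac{\phi'(s_0)-\phi'(s_0-\log t)}{\phi''(s_0)}=\int_0^{\log t}\frac{\phi''(s_0-\tau)}{\phi''(s_0)}\,d\tau\]
would be within $1$ of $\log t$ on $[1,n]$. But $g$ is a rational function of additive complexity at most $(\sigma+1)^2$.

On a piece of the second kind, $\phi$, $\phi'$ and $|\phi''|$ are monotone. By \eqref{eq:compare} we have $|\phi'|\le9$ at distance more than $2$ from the ends. Hence $|\phi''|\le18$ on the interval $J$ of points at distance more than $3$ from the ends. Say $|\phi''|$ decreases; the other case is symmetric. Then $|\phi''(\tau)|\le18e^{-\epsilon(\tau-s)}$ for $s\le\tau$ in $J$. So on $J$ the affine function
\[\phi(s)-\int_s^{\sup J}(\tau-s)\phi''(\tau)\,d\tau\]
is within $18\epsilon^{-2}$ of $\phi$, and within $18\epsilon^{-2}+4$ of $T/d$.

What is left of $\R$ consists of boundedly many intervals of bounded length, on which the Lipschitz property suffices.
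\end{proof}

We turn to \eqref{eq:gen} and put $\rho=d-\gamma\ge11d/12$. The function $F^2$ is not constant on the unit circle, since $F$ is squarefree of degree at least $3$. Cut the upper half of the circle at the critical points of $F^2$ and at the multiples of $\pi/4$. This gives at most $\nu(F)+4$ sectors, and we fix one of them. There is an orthonormal basis $u,w$ in which its directions are
\[u\cos\theta+w\sin\theta,\qquad 0\le\theta\le\theta_0\le\pi/4,\]
and such that $|F|$ increases with $\theta$ along this arc. At most one primitive vector has $\theta=0$. By a \emph{solution} we now mean a primitive vector in the sector which satisfies \eqref{eq:gen} and has $\theta>0$. It is determined by its \emph{position} $s=-\log\tan\theta\ge0$.

Put $f(t)=F(u+tw)$, $a_j=|L_j(u)|$ and $b_j=|L_j(w)|$. The function $T$ of Lemma \ref{lem:polygon} is
\[T(s)=\sum_j\log\max\{a_j,b_je^{-s}\},\]
and almost everywhere $T'=-k$, where $k(s)=\#\{j:a_j<b_je^{-s}\}$ is non-increasing. Let $s_*$ be the least $s\ge0$ with $k(s)\le d/2$. Then $s_*\le\log(1/\delta)$ for every admissible $\delta$. For $s\geq0$ define
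\[U(s)=\frac{\log h+3d-T(s)}\rho,\qquad\psi(s)=s-2U(s),\]
\[\Delta(s)=\frac1{d-1}\left(\int_0^s(d-k)(d-k-1)+\int_s^\infty k(k-1)\right),\]
and put $B=2\log h+7d+\gamma s_*$. Note that $0\le U'\le12/11$.

The estimate for the discriminant in the next proof refines Mahler's \cite{M64} by taking clusters of zeroes into account. A similar one is used in \cite{C26}, Section 5.

\begin{lem}\label{lem:sector}
A solution $P$ at position $s$ satisfies $\log\|P\|\le U(s)$. Solutions $P\ne P'$ at positions $s<s'$ satisfy
\begin{equation}\label{eq:det}
1\le|\det(P,P')|\le e^{U(s)+U(s')}(e^{-s}-e^{-s'}).
\end{equation}
For all $s\ge0$ we have
\begin{equation}\label{eq:psi}
\Delta(s)\ge\tfrac d6|s-s_*|,\qquad\rho\psi(s)\ge\tfrac12\Delta(s)-B.
\end{equation}
\end{lem}

\begin{proof}
By monotonicity and Lemma \ref{lem:mahler},
\[\frac{|F(P)|}{\|P\|^d}\ge2^{-d/2}\max_{0\le t\le e^{-s}}|f(t)|\ge e^{T(s)-3d}.\]
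This gives the first claim, and \eqref{eq:det} follows.

Both integrands in $\Delta$ are non-negative, and $l(l-1)/(d-1)\ge d/6$ for every integer $l\ge d/2$. This proves the first part of \eqref{eq:psi}.

Write $M_j=\max\{a_j,b_j\}$ and $a_j=M_je^{-r_j}$ with $0\le r_j\le\infty$. For $s\ge0$, $k(s)$ is the number of $r_j>s$. We have
\[|\det(L_i,L_j)|\le a_ib_j+a_jb_i\le2M_iM_je^{-\min\{r_i,r_j\}}.\]
The product of the left-hand sides over all $i\ne j$ is the absolute value of the discriminant, so it is at least $1$. Therefore
\[2T(0)\ge\frac1{d-1}\int_0^\infty k(k-1)-d\log2.\]
Now use $T(s)=T(0)-\int_0^sk$ and the identity
\[d-2k+\frac{k(k-1)}{d-1}=\frac{(d-k)(d-k-1)}{d-1}\]
to get $\rho\psi(s)\ge\Delta(s)-\gamma(s-s_*)-B$. Finally $\gamma|s-s_*|\le\frac12\Delta(s)$.
\end{proof}

We call a solution \emph{central} if $|s-s_*|\le24B/d$, and \emph{outer} otherwise.

\begin{lem}\label{lem:outer}
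The number of outer solutions is $\ll\log\log d$. It is also bounded in terms of $\sigma$.
\end{lem}

\begin{proof}
We fix one side of $s_*$ and use the coordinate $z=|s-s_*|$ on it. Put $m=k$ on the side $s>s_*$ and $m=d-k$ on the side $s<s_*$. In both cases $m$ is a non-increasing function of $z$, with integer values in $[0,d/2]$.

At an outer solution we have $z>168$, and \eqref{eq:psi} gives $\rho\psi\ge\Delta/4$. Let $P\ne P'$ be outer solutions on our side with coordinates $z<z'$, and let $s$ be the position of $P$. By \eqref{eq:det}, $\rho\log|\det(P,P')|+\rho\psi(s)$ is at most $\int_z^{z'}k$ on the side $s>s_*$, and at most $\int_z^{z'}(\rho-k)$ on the other. In both cases
\begin{equation}\label{eq:gap}
0\le\rho\log|\det(P,P')|\le\int_z^{z'}m-\tfrac14\Delta(s).
\end{equation}
In particular, at most one outer solution on our side has $m=0$.

\medskip
\emph{Solutions with $m\ge2$.} Let $z_1<\dots<z_n$ be the coordinates of such solutions. For $i<n$ put
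\[I_i=\frac1d\int_{z_i}^{z_{i+1}}m,\qquad\mu_i=\frac{I_i}{z_{i+1}-z_i}.\]
The $\mu_i$ are non-increasing and lie in $[2/d,1/2]$. At the $i$-th solution, one of the two terms of $\Delta$ is at least $dz_i/6$. The other is at least
\[\frac1{2d}\int_{z_i}^{z_n}m^2\ge\frac d2\sum_{j\ge i}\mu_jI_j\]
by the Cauchy-Schwarz inequality. So \eqref{eq:gap} gives
\begin{equation}\label{eq:chain}
24I_i\ge z_i+\sum_{j\ge i}\mu_jI_j\ge\sum_{j<i}\frac{I_j}{\mu_j}+\sum_{j\ge i}\mu_jI_j .
\end{equation}

Among the indices with $\mu_i>24^{-4}$, take one for which $I_i$ is least. Then \eqref{eq:chain} shows that there are at most $24^5$ such indices. Next, \eqref{eq:chain} gives $I_{i+2}\ge I_i/(24\mu_i)^2$ as well as $24I_i\ge\mu_{i+2}I_{i+2}$. Hence
\begin{equation}\label{eq:square}
24^3\mu_{i+2}\le(24^3\mu_i)^2\qquad(i\le n-3).
\end{equation}
For $i>24^5$ we have $24^3\mu_i\le1/24$, so from there on the $\mu_i$ decrease doubly exponentially. As $\mu_i\ge2/d$, we get $n\ll\log\log d$.

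For the bound in terms of $\sigma$ we apply Lemma \ref{lem:polygon} to $f$, whose complexity is at most $\sigma+2$. We have $z_{i+1}-z_i\ge2I_i\ge z_i/12$. So there is $i_0>24^5$, depending only on $\sigma$, such that $I_i\ge4C_1$ for $i\ge i_0$. Suppose that $i\ge i_0$ and that the solutions with indices $i,\dots,i+3$ lie in one of the intervals of Lemma \ref{lem:polygon}. Since $T'=-k$, there is a number $\mu$ with
\[|I_j-\mu(z_{j+1}-z_j)|\le2C_1\le I_j/2\qquad(j=i,i+2).\]
Then $\mu_i/2\le\mu\le3\mu_{i+2}/2$, whereas $\mu_{i+2}\le\mu_i/24$ by \eqref{eq:square}. This contradiction shows that $n\le i_0+3C_1$.

\medskip
\emph{Solutions with $m=1$.} Let $P_1,\dots,P_n$ be such solutions, $n\ge3$, with positions $s_i$ and coordinates $z_1<\dots<z_n$. By \eqref{eq:gap},
\begin{equation}\label{eq:growth}
z_{i+1}\ge(1+d/24)z_i.
\end{equation}
Put $t_i=e^{-s_i}$. On the side $s>s_*$ exactly one index $j$ has $a_j<b_jt_n$. On the other side exactly one has $a_j\ge b_jt_n$. Let $L=L_j$ for this index. By uniqueness, $L$ is proportional to its complex conjugate. So
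\[\alpha=-L(P_2)/L(P_1)\]
is a non-zero real zero of $F(tP_1+P_2)\in\Z[t]$.

For $i=1,2$ and all $l$ we have
\[|L_l(P_i)|\le2e^{U(s_i)}\max\{a_l,b_lt_i\}\le2e^{U(s_1)+3z_2}\max\{a_l,b_lt_1\}.\]
Moreover $dU(s_1)+T(s_1)=\gamma U(s_1)+\log h+3d$, and $U(s_1)\le s_*+z_1$ because $\psi(s_1)>0$. Multiplying over $l$ and using $B<dz_1/24$, we find
\[\log M(\alpha)\le B+\gamma z_1+3dz_2\le dW,\qquad W=4z_2.\]

For $i\ge3$ put $p_i=\det(P_i,P_2)$ and $q_i=\det(P_1,P_i)$. The fractions $p_i/q_i$ are distinct, and $\log|q_i|\le z_i/\rho\le12z_i/(11d)$ by \eqref{eq:gap}. Applying $L$ to the identity $\det(P_1,P_2)P_i=p_iP_1+q_iP_2$ gives
\[\left|1-\frac{p_i}{q_i\alpha}\right|=\frac{|t_2-t_1|}{|t_i-t_1|}\cdot\frac{|L(u+t_iw)|}{|L(u+t_2w)|}\le4e^{z_2-z_i}.\]
Indeed, the two factors are at most $1$ and $4t_i/t_2$ on the side $s>s_*$, and at most $t_2/t_i$ and $4$ on the other side. As $|\alpha|\le e^{dW}$, we get $0<|\alpha-p_i/q_i|\le e^{2dW-z_i}$. If $z_i\ge11dW$, this is at most
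\[e^{-9z_i/11}\le\max\{|q_i|,e^W\}^{-3d/4}.\]
By Lemma \ref{lem:TS} there are $\ll1$ such indices. By \eqref{eq:growth} there are also $\ll1$ indices with $z_i<11dW=44dz_2$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Put $f_0(t)=F(t,1)$. Apart from $y=0$, the critical directions of $F^2$ correspond to real zeroes of $f_0$ or of $d\cdot tf_0-(1+t^2)f_0'$. By Lemma \ref{lem:zeroes}, $\nu(F)$ is therefore bounded in terms of $\sigma$. Let $K$ be the number of sectors plus the number of outer solutions in all of them. By Lemma \ref{lem:outer}, $K$ is bounded in terms of $\sigma$, and $K\ll\nu(F)\log\log d$. So it suffices to prove (a) and (b) with an absolute multiple of $K$ in place of $C(\sigma)$.

Call two consecutive central solutions in a sector a \emph{close pair} if their positions differ by at most $1$. In each sector, the number of central solutions exceeds the number of close pairs by at most $1+48B/d$.

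For a close pair at positions $s<s'$, \eqref{eq:det} gives $1\le e^2\int_s^{s'}e^{-\psi}$. By \eqref{eq:psi} we have $\int_0^\infty e^{-\psi}\le24e^{B/\rho}$. So a sector contains
\[\ll e^{B/\rho}\ll(h^2\delta^{-\gamma})^{1/\rho}\]
central solutions. This proves (b).

For (a) we take $\gamma=0$ and count the close pairs of all sectors together. A close pair spans with the origin a triangle of area at least $\frac12$, on which
\[\log|F|\le d\log2+dU(s')+T(s)\le\log h+5d.\]
These triangles do not overlap, so by Bean's theorem there are $\ll h^{2/d}$ of them. With $Y=h^{1/d}$, the number of primitive solutions of \eqref{eq:thue} is thus $\ll Y^2+K(1+\log Y)$. An arbitrary solution is $gP$ with $1\leq g\le Y$, where $P$ is a primitive solution for $h/g^d$. The total number is
\[\ll\sum_{g\le Y}\Bigl(\frac{Y^2}{g^2}+K\Bigl(1+\log\frac Yg\Bigr)\Bigr)\ll Y^2+KY.\qedhere\]
\end{proof}

\section{Examples}

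A form with $s+1$ non-zero coefficients has additive complexity at most $s$. The next simplest forms are sums of products of powers.

\begin{cor}
Let $Q_1,\dots,Q_l$ be real binary forms with at most $s+1$ non-zero coefficients each. Suppose that
\[F=\sum_{i=1}^{r}b_i\prod_{j=1}^{l}Q_j^{n_{ij}}\qquad(b_i\in\R,\ n_{ij}\in\Z_{\ge0})\]
is an integral form of degree $d\ge3$ with non-zero discriminant. Then \eqref{eq:thue} has at most $c\,h^{2/d}+C(r+ls)\,h^{1/d}$ solutions.
\end{cor}

\begin{proof}
Each $Q_j$ takes at most $s$ additions and the sum takes $r-1$.
\end{proof}

This covers, with arbitrary multiplicities inserted, the forms of Ankeny-Brauer-Chowla type considered in \cite{D17}:
\[\prod_{i=1}^m(x-a_iy)^{k_i}\prod_{j=1}^n(x^2+b_jxy+c_jy^2)^{l_j}\pm y^d.\]
If $d\geq 3$ and the discriminant is non-zero, such a form takes the values $\pm1$ a number of times bounded in terms of $m+n$.

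The term $h^{2/d}$ in the Main Theorem is needed already for $x^d+y^d$. The constant $C(\sigma)$ must grow at least linearly, because the Eisenstein form $x^d+2\prod_{i=1}^d(ix-y)$ has complexity at most $d+1$ and equals $1$ at $(1,1),\dots,(1,d)$. In part (c), $\nu(F)$ cannot be replaced by a function of the number of real zeroes, as $x^{2n}+2\prod_{i=1}^n(ix-y)^2$ shows. The last two examples are well known; see \cite{A12}. We do not know whether the factor $\log\log d$ in (c) is necessary.

\section{Applications}

We now pass to inhomogeneous equations. The length of a polynomial is the sum of the absolute values of its coefficients.

\begin{thm}\label{thm:inhom}
Let $F$ be as in the Main Theorem and let $\delta$ be admissible for $F$. Let $G\in\Z[x,y]$ be non-zero, of degree $\gamma\le d/12$ and length $h$. Then
\[F(x,y)=G(x,y)\ne0\]
has at most $(\gamma+1)C(\sigma)(h^2\delta^{-\gamma})^{1/(d-\gamma)}$ solutions in integers. The value $\delta=2^{-8}M(F(t,1))^{-12/d}$ is always admissible.
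\end{thm}

\begin{proof}
A solution is $gP$ with $g\ge1$ and $P$ primitive, and then $P$ satisfies \eqref{eq:gen}. For given $P$, the equation $g^dF(P)=G(gP)$ has at most $\gamma+1$ positive roots $g$ by Descartes' rule.

Suppose that $\delta\le\frac12$ is not admissible. Then $|\det(L_i,L_j)|\le2\delta\|L_i\|\|L_j\|$ for at least $d(d-1)/6$ ordered pairs $i\ne j$. Estimating the other factors of the discriminant by Hadamard's inequality, we get $1\le(2\delta)^{d/6}\prod_j\|L_j\|^2$. As $\prod_j\|L_j\|\le2^{d/2}M(F(t,1))$, this forces $\delta\ge2^{-7}M(F(t,1))^{-12/d}$.
\end{proof}

\begin{cor}
Let $G\in\Z[x,y]$ be non-zero. For all integers $a$ and all odd $d\ge\max\{3,12\deg G\}$, the number of integral solutions of
\[(x-ay)(x^2+y^2)^{\frac{d-1}2}-y^d=G(x,y)\ne0\]
is bounded in terms of $G$ alone. In particular, the number of solutions of \eqref{eq:dill} is bounded by an absolute constant for all $a$ and all odd $d\ge13$.
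\end{cor}

\begin{proof}
Let $d=2n+1$ and $A(t)=(t-a)(t^2+1)^n-1$, so that $\sigma\le3$. A multiple zero of $A$ would be an algebraic integer satisfying $dt^2-2nat+1=0$, and hence would be $\pm1$. But $A(\pm1)$ is odd. So the discriminant is non-zero.

We claim that $\delta=2^{-32}$ is admissible. If $|a|\le2^d$, then $M(A)\le4^d$ and this follows from Theorem \ref{thm:inhom}. If $|a|>2^d$, Rouch\'e's theorem places $d-1$ zeroes of $A$ in the discs $|t\pm i|<\frac12$. The corresponding factors satisfy $|L_j(u)|\ge\|L_j\|/16$ for all real unit vectors $u$, and the claim follows again.

Now apply Theorem \ref{thm:inhom}. For \eqref{eq:dill}, note that $(0,0)$ is the only solution with $x+y=0$, since $A(-1)\ne0$.
\end{proof}

\section{Applications II}\label{sec:II}

\begin{thm}
Let $d\ge25$ be odd. There is an effectively computable $a_1(d)$ such that for $|a|\ge a_1(d)$ the only integral solutions of \eqref{eq:dill} are $(0,0)$, $(\pm1,0)$ and, if $a=-b^{d-1}-1$ with $b\in\mathbb N$, $\pm(ab,b)$.
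\end{thm}

\begin{proof}
Here the implied constants depend effectively on $d$, and $|a|$ is large. The solutions with $y=0$ are as stated, so by symmetry let $y>0$. Write $d=2n+1$, and let $\xi$ be the zero of $(t-a)(t^2+1)^n-1$ with $|\xi-a|<1$. It is shown in \cite{D17}, Section 6, that
\begin{equation}\label{eq:fromdill}
|\xi-x/y|\ll|a|^{2-d}y^{1-d},\qquad y\le2^{189d^2}|a|^{56d^2}.
\end{equation}
So $y=|a|^\lambda$ with $0\le\lambda\le57d^2$.

Let $z$ be a variable. The polynomial $(t-z)(t^2+1)^n-1$ is irreducible over $\Q(z)$. It has a zero $\Xi=z+z^{1-d}+\cdots$ in $\Q((1/z))$, which converges for large $|z|$, and $\Xi(a)=\xi$. Its other zeroes tend to $\pm i$ as $z\to\infty$. Let $p_j/q_j$ be the convergents of the continued fraction of $\Xi$, with $p_j,q_j\in\Z[z]$ coprime over $\Q$, and put $n_j=\deg q_j$. Then $p_0/q_0=z$, $n_0=0$, $n_1=d-1$ and $\deg(q_j\Xi-p_j)=-n_{j+1}$.

Choose $j$ with $n_j\le\lambda+\frac12<n_{j+1}$. Only boundedly many $j$ can occur. By \eqref{eq:fromdill},
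\[|q_j(a)x-p_j(a)y|\ll|a|^{\lambda+\frac12-(d-2)(\lambda+1)}+|a|^{-1/2}.\]
So this integer vanishes and $x/y=p_j(a)/q_j(a)$. The greatest common divisor of $p_j(a)$ and $q_j(a)$ is bounded, whence $y\gg|a|^{n_j}$. Comparing $|\xi-x/y|\gg|a|^{-n_j-n_{j+1}}$ with \eqref{eq:fromdill}, we obtain $n_{j+1}\ge(d-2)(n_j+1)$. Therefore the non-zero polynomial
\[R=(p_j-zq_j)(p_j^2+q_j^2)^n-q_j^d\]
has degree $(d-1)(n_j+1)-n_{j+1}\le n_j+1$.

Suppose that $j\ge1$. Then $p_j-zq_j$ has degree $n_j-d+1$, and the two terms of $R$ are coprime and non-constant. By the theorem of Mason and Stothers \cite{M84}, their degree is less than the number of distinct zeroes of their product with $R$. Thus
\[dn_j<(n_j-d+1)+2(n_j+1)+n_j+(n_j+1)<5n_j,\]
which is absurd. Hence $j=0$ and $x=ay$, and \eqref{eq:dill} becomes $a=-y^{d-1}-1$.
\end{proof}

\end{document}
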